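\documentclass{article}
\usepackage{times,amsmath,amssymb,algorithm,algorithmic}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{{\tt tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Log-determinant Computation in Smoothed Almost-linear Time\\ through Iterated Matrix Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic estimators approximate $\log|\det C|$ for a $d\times d$ matrix with $m$ non-zero entries to additive error $\eps d$. Their cost is proportional to $m$ but grows polynomially with the condition number. We show that the condition number disappears under smoothed analysis. Take any square matrix and perturb each non-zero entry by Gaussian noise of relative size $\sigma$. The log-determinant of the result can be approximated within $\eps d$ in time $m^{1+o(1)}\poly(1/\eps,1/\sigma)$, although the perturbed matrix may still be exponentially ill conditioned. The algorithm minimizes a regularized log-determinant over all diagonal scalings, by alternating stochastic diagonal estimation with matrix scaling. Without any perturbation, the same algorithm replaces the condition number by that of the best two-sided diagonal scaling. It also estimates the eigenvalue distribution of an arbitrary non-normal matrix, under a structured perturbation, in almost-linear time.
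\end{abstract}

\section{Introduction}

Log-determinants normalize Gaussian densities and changes of variables, and they determine where the eigenvalues of a matrix lie. Exact factorization is too expensive for large sparse matrices. Han, Malioutov and Shin \cite{hms} combined Chebyshev expansions with stochastic trace estimation to approximate $\log|\det C|$ within $\eps d$ for any non-singular $C\in\R^{d\times d}$. Their method uses only matrix-vector products, but the number of products grows with the condition number $\kappa(C)$. It runs in linear time only for well-conditioned input.

For non-symmetric matrices this restriction is severe. Let $C$ be tridiagonal, with $5$ on the diagonal, $16$ above it and $1/4$ below it. Then $\det C=(4^{d+1}-1)/3$, while a minor of order $d-1$ equals $16^{d-1}$. So $C$ has an exponentially small singular value, and it still has one after a small relative perturbation of its entries. Regularizing that singular value gives a wrong answer, because
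\[
\tfrac12\log\det(\tau^2I+C^\top C)\ \ge\ (d-1)\log16+\log\tau .
\]
In this example a diagonal scaling removes the difficulty, but the scaling has exponential range. We show that after a small perturbation, a diagonal scaling removes the difficulty for every matrix, and that it can be found in almost-linear time.

\medskip\noindent{\bf Contribution.}
Let $C$ be an arbitrary real or complex square matrix with $m$ non-zero entries. Put $X_{ij}=C_{ij}(1+\sigma g_{ij})$, where the $g_{ij}$ are independent standard Gaussians. Our main result, Theorem~\ref{thm:main}, approximates $\log|\det X|$ within $\eps d$ in time
\[
m^{1+o(1)}\,\poly(1/\eps,1/\sigma).
\]
There is no assumption on the singular values, the sparsity pattern or the row degrees. The entries may range over $2^{\pm\poly(m)}$. To our knowledge, no bound free of the condition number was known for this problem other than by exact elimination. The theorem has two ingredients. One is a convex program whose value is close to the log-determinant of every such $X$ (Theorem~\ref{thm:gap}). The other is an almost-linear algorithm for that program (Theorem~\ref{thm:opt}).

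The algorithm also gives a worst-case result for unperturbed matrices, in which $\kappa(C)$ is replaced by a scaling-invariant quantity (Corollary~\ref{cor:scaled}). That quantity is at most $9$ in the example above. Finally, we apply the main theorem to the eigenvalue distribution of non-normal matrices (Corollary~\ref{cor:eig}).

Our condition-free guarantee is smoothed, and we do not obtain it in the worst case. A worst-case version would decide whether a sparse matrix is singular, and we know of no subquadratic algorithm for that. The polynomials in our running times have large degree, and we report no experiments.

\medskip\noindent{\bf Related work.}
The estimators that followed \cite{hms}, based on Taylor series \cite{bdkkz} or Lanczos quadrature \cite{ucs,ck}, also depend polynomially on the condition number. Laplacians admit faster special methods \cite{dppr,ly}. For general matrices, elimination takes $d^{\omega+o(1)}$ operations, where $\omega\le9/4$ \cite{oai}. Spectral density estimation has recently been extended from Hermitian to normal matrices \cite{mmsuw}.

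Smoothed analysis in linear algebra usually shows that a perturbation makes a condition number polynomial in $d$ \cite{sst,ssz,cddr}. That is too weak for a linear-time bound. For our perturbations it is also false. Sankar, Spielman and Teng \cite{sst} argued for noise that respects sparsity and analyzed it for symmetric matrices. Cheung and Cucker \cite{cc} bounded the smoothed componentwise condition number of sparse determinants. Rump \cite{rump} related diagonal scaling to the componentwise distance to singularity. In physics, exponential scalings appear as imaginary gauge fields \cite{hn}, and minimization over them underlies the amoeba formulation of non-Hermitian band theory \cite{wsw}.

Our proof of Theorem~\ref{thm:gap} uses the capacity method of Gurvits \cite{gur}, in the two-polynomial form developed by Anari and Oveis Gharan \cite{ao}. It also uses a row-by-row comparison of a determinant with its second moment. That idea goes back to Barvinok \cite{bar}, and Han and Song \cite{hs} recently used row replacement for inhomogeneous random matrices. Kargin \cite{kar} relates determinants of matrix semicircular elements to capacity. Our optimization method is mirror descent under relative smoothness \cite{bbt,lfn}.

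\medskip\noindent{\bf Organization.}
Section~\ref{sec:back} collects the tools. Section~\ref{sec:scheme} gives the algorithms and their guarantees. Sections~\ref{sec:opt} and~\ref{sec:gap} prove the two ingredients. The appendix proves the corollaries and one lemma from Section~\ref{sec:back}.

\section{Background}\label{sec:back}

We regard a sparsity pattern as a bipartite graph $(V,E)$. Here $V$ consists of $d$ row vertices and $d$ column vertices, and $m=|E|\ge2$. For $a\in\R^V$ and an edge $e=uv$, write $a_e=a_u+a_v$. For $p\in\R^E$, the vector of \emph{marginals} is $(Bp)_v=\sum_{e\ni v}p_e$.

An entry that lies in no perfect matching of the pattern does not affect the determinant. Such entries can be removed in time $m^{1+o(1)}$, by one matching computation \cite{ckl} followed by a strongly connected components computation. So we assume \emph{total support}: every edge lies in a perfect matching. Averaging one perfect matching through each edge gives
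\begin{equation}\label{eq:one}
\one=B\bar p\quad\text{for some }\bar p\text{ with }\bar p_e\ge1/m\text{ for all }e.
\end{equation}

We count arithmetic operations, including $\exp$ and $\log$, at unit cost. All given non-zero entries and noise levels have absolute value $2^{\pm m^{O(1)}}$. ``With high probability'' means with probability $1-m^{-C}$ for any desired constant $C$.

\subsection{Matrix Scaling}

For positive weights $c\in\R^E$ and $a\in\R^V$, define
\[
w_e(a)=c_e\exp(2a_e),\qquad S(a)=\tfrac12\sum_{e}w_e(a),\qquad r(a)=\nabla S(a)=Bw(a).
\]
Matrix scaling asks for an $a$ with prescribed marginals $r(a)$. The following lemma is a form of the almost-linear scaling algorithm of Chen et al.\ \cite{ckl}. We derive it in Appendix~\ref{app:scale}.

\begin{lemma}\label{lem:scale}
Let $|\log c_e|\le m^{O(1)}$. Let $y\le m^{O(1)}$ be the marginal vector of some $p$ with all $p_e\ge1/(5m)$. For every constant $C$, a procedure ${\tt Scale}(y)$ finds, in time $m^{1+o(1)}$ and with high probability, a vector $a$ with
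\[
\|r(a)-y\|_\infty\le m^{-C},\qquad \|a\|_\infty=O(m^{C_0}).
\]
The exponent $C_0$ does not depend on $C$.
\end{lemma}

\subsection{Expander Decomposition}

\begin{lemma}[Li and Saranurak \cite{ls}]\label{lem:exp}
Let $0<w_e\le m^{O(1)}$ and $m^{-O(1)}\le\eta\le1$. In time $m^{1+o(1)}$ one can partition $V$ into clusters such that:
\begin{itemize}
\item the edges between clusters have total weight at most $\eta d$;
\item for each cluster $P$ and each $A\subset P$, the edges between $A$ and $P\setminus A$ have weight at least $\phi\min(|A|,|P\setminus A|)$, where $\phi=\eta/m^{o(1)}\le\eta$.
\end{itemize}
\end{lemma}

This is their weighted decomposition with equal vertex demands. It is applied after discarding edges of weight below $\eta/(2m)$ and rescaling.

\subsection{Stable Polynomials}

A real polynomial is \emph{stable} if it does not vanish when all variables have positive imaginary part. We use the following facts \cite{bb,wag}. If $H$ is Hermitian, then $\det(\diag(x)+H)$ is stable. A stable polynomial remains stable, or becomes zero, under each of these operations:
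\begin{itemize}
\item differentiation;
\item setting a variable to a real value;
\item applying $1-\lambda\,\partial_z\partial_y$, for $\lambda>0$ and two of its variables $z,y$.
\end{itemize}
The last fact holds because the symbol $1-\lambda zy$ is stable \cite{bb}. A stable polynomial in one variable has only real roots.

\section{Log-determinant Approximation Scheme}\label{sec:scheme}

We first give an algorithm for a convex relaxation of the log-determinant. We then use it as a subroutine for general matrices.

\subsection{Algorithm for the Regularized Log-determinant}

Let $X$ be a complex matrix supported on $E$. For $a\in\R^V$, let $K(a)$ be the scaled matrix with entries $X_e\exp(a_e)$. Given weights $c$ and $\gamma>0$, define
\[
f(a)=\tfrac12\log\det\big(I+K(a)^*K(a)\big)-\sum_{v}a_v,\qquad
\Phi(a)=f(a)+\gamma S(a),\qquad
\Phi^\star=\inf_a\Phi(a).
\]
Since $\log|\det K(a)|=\log|\det X|+\sum_va_v$, we always have
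\begin{equation}\label{eq:upper}
\Phi^\star\ge\log|\det X|.
\end{equation}
For a matrix $K$, let $\mu(K)\in(0,1]^V$ list the diagonal of $(I+KK^*)^{-1}$ on the rows and that of $(I+K^*K)^{-1}$ on the columns. We will see that $\nabla f=-\mu$, so a minimizer satisfies $\gamma r=\mu$. Algorithm~\ref{alg:opt} approaches this equation by a damped iteration on the marginals.

Call $x\in\R^V$ \emph{balanced} on a cluster if its sum over the rows of the cluster equals its sum over the columns.

\begin{algorithm}[h]
\caption{Regularized log-determinant by iterated scaling}\label{alg:opt}
\begin{algorithmic}
\STATE {\bf Input:} matrix $X$, weights $c$, parameters $\gamma$ and $\eps$
\STATE {\bf Initialize:} $T\leftarrow\lceil40/(\eps\gamma)\rceil$, $\chi\leftarrow\eps\gamma/30$, $\eta\leftarrow\eps^2\gamma/100$, $a^0\leftarrow{\tt Scale}(\one)$
\FOR{$t=0$ {\bf to} $T-1$}
\STATE Partition $V$ by Lemma~\ref{lem:exp}, with weights $w(a^t)$ and parameter $\eta$
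\STATE $K^\circ\leftarrow K(a^t)$ with all entries between different clusters set to zero
\STATE $\hat\mu\leftarrow$ an estimate of $\mu(K^\circ)$ with error at most $\chi\phi/2$ in every coordinate
\STATE On each cluster, add a constant to $\hat\mu$ on the rows and subtract it on the columns, so that $\hat\mu-\one$ is balanced
\STATE $a^{t+1}\leftarrow{\tt Scale}\big((4r(a^t)+\hat\mu)/(4+\gamma)\big)$
\STATE $\Gamma_{t+1}\leftarrow$ an estimate of $\Phi(a^{t+1})$ with error at most $\eps d/2$
\ENDFOR
\STATE {\bf Output:} $\Gamma\leftarrow\min_t\Gamma_t$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:opt}
Let Algorithm~\ref{alg:opt} be run on the following input:
\begin{itemize}
\item weights $c$ on a pattern with total support, with $|\log c_e|\le m^{O(1)}$;
\item a matrix $X$ supported on this pattern, with $|X_e|^2\le c_e$ for all $e$;
\item parameters $\eps,\gamma\in[1/m,1]$.
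\end{itemize}
With probability at least $0.99$, it stops within time $m^{1+o(1)}\poly(1/\eps,1/\gamma)$ and satisfies $|\Gamma-\Phi^\star|\le\eps d$.
\end{theorem}

The proof is in Section~\ref{sec:opt}. Runs that exceed the time bound are aborted. The median of $O(\log(1/\zeta))$ runs then fails with probability at most $\zeta$.

\subsection{Algorithm for General Matrices}

A \emph{Gaussian matrix} on the pattern $E$ has entries
\[
X_e=M_e+s_eg_e\quad(e\in E)
\]
and is zero elsewhere. Here $M_e\in\mathbb C$, $s_e>0$, and the $g_e$ are independent real standard Gaussians. We call it \emph{$\sigma$-smooth} if $s_e\ge\sigma|M_e|$ for all $e$. The perturbation $C_{ij}(1+\sigma g_{ij})$ of a real matrix is an example.

For a complex matrix $C$ we allow the noise on each entry to carry a fixed phase, so that $X_e=M_e+\omega_es_eg_e$ with $|\omega_e|=1$. The phases play no role in the proofs, and we omit them from the notation.

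The next theorem, proved in Section~\ref{sec:gap}, says that \eqref{eq:upper} is nearly tight for every Gaussian matrix.

\begin{theorem}\label{thm:gap}
Let $X$ be a Gaussian matrix whose pattern contains a perfect matching. Define $\Phi^\star$ with weights $c_e=s_e^2$ and any $\gamma>0$. Then
\[
0\le\E\big[\Phi^\star-\log|\det X|\big]\le3\gamma^{1/4}d .
\]
\end{theorem}

\begin{algorithm}[h]
\caption{Log-determinant approximation for smoothed matrices}\label{alg:main}
\begin{algorithmic}
\STATE {\bf Input:} a realization of $X$, the noise levels $s$, parameters $\sigma,\eps,\zeta$
\STATE Delete the entries that lie in no perfect matching
\STATE $\Lambda\leftarrow1/\sigma+\sqrt{2\log(8m/\zeta)}$, \ $c_e\leftarrow\Lambda^2s_e^2$, \ $\gamma\leftarrow(\eps\zeta/20)^4/\Lambda^2$
\STATE If $\gamma<1/m$, compute $\Gamma=\log|\det X|$ by Gaussian elimination
\STATE Otherwise, $\Gamma\leftarrow$ the median of $O(\log(2/\zeta))$ runs of Algorithm~\ref{alg:opt} on $X,c,\gamma,\eps/2$
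\STATE {\bf Output:} $\Gamma$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\eps,\sigma,\zeta\in(0,1)$. Let $X$ be any $\sigma$-smooth Gaussian matrix whose pattern has $m$ entries and contains a perfect matching. Algorithm~\ref{alg:main} runs in time $m^{1+o(1)}\poly(1/\eps,1/\sigma,1/\zeta)$, and
\[
\Pr\big[\ \big|\log|\det X|-\Gamma\big|\le\eps d\ \big]\ge1-\zeta .
\]
The probability is over $X$ and the random choices of the algorithm.
\end{theorem}

\begin{proof}
If $\gamma<1/m$, then $d\le m\le\poly(1/\eps,1/\sigma,1/\zeta)$, so elimination meets the time bound.

Otherwise, a union bound gives $|X_e|^2\le c_e$ for all $e$, except with probability $\zeta/4$. On this event, Theorem~\ref{thm:opt} gives $|\Gamma-\Phi^\star|\le\eps d/2$, except with probability $\zeta/4$.

The value $\Phi^\star$ depends on $\gamma$ and $c$ only through $\gamma c_e=(\eps\zeta/20)^4s_e^2$. By Theorem~\ref{thm:gap}, the non-negative variable $\Phi^\star-\log|\det X|$ has mean at most $3\eps\zeta d/20$. By Markov's inequality it exceeds $\eps d/2$ with probability at most $0.3\zeta$.
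\end{proof}

If the pattern has no perfect matching, then $\det X=0$, and the first step of the algorithm detects this. So the problem contains bipartite perfect matching. Replacing the factor $m^{o(1)}$ by a polylogarithm would give the same improvement for matching.

The log-determinant of a Gaussian matrix is concentrated, and its mean can be computed with high confidence.

\begin{corollary}\label{cor:mean}
In the setting of Theorem~\ref{thm:main}, $\mathbf{Var}[\log|\det X|]=O(d)$. Given $M$ and $s$, one can approximate $\E\log|\det X|$ within $\eps d$, with probability $1-\zeta$, in time $m^{1+o(1)}\poly(1/\eps,1/\sigma)\log(2/\zeta)$.
\end{corollary}

For an unperturbed non-singular matrix, define
\[
\bar\kappa(C)=\inf_{D_1,D_2}\ \frac1d\,\|D_1CD_2\|_F\,\|(D_1CD_2)^{-1}\|_F ,
\]
where $D_1,D_2$ range over positive diagonal matrices. This is at most $\kappa(D_1CD_2)$ for every scaling, and in particular at most $\kappa(C)$.

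\begin{corollary}\label{cor:scaled}
Given any non-singular $C$ with $m$ non-zero entries and a bound $\kappa\ge\bar\kappa(C)$, one can approximate $\log|\det C|$ within $\eps d$, with probability $1-\zeta$, in time $m^{1+o(1)}\poly(\kappa,1/\eps)\log(2/\zeta)$.
\end{corollary}

The algorithm is not told the scaling, and the scaling may have exponential range.

\subsection{Application to Eigenvalue Distributions}

The eigenvalues of a non-normal matrix are not determined by its singular values. They can be recovered from the function $z\mapsto\log|\det(X-zI)|$, as in Girko's method. The shifts $z$ of interest lie inside the pseudospectrum, where $X-zI$ is ill conditioned. This is why a condition-free bound is needed.

\begin{corollary}\label{cor:eig}
Let $C$ be any $d\times d$ matrix with $m$ non-zero entries, normalized so that $\|C\|_F^2\le d$. For $\sigma\in(0,1)$, let $X$ be obtained by adding independent Gaussian noise of standard deviation $\sigma|C_{ij}|$ to each off-diagonal entry, and of standard deviation $\sigma\sqrt{1+|C_{ii}|^2}$ to each diagonal entry. Let $\nu$ be the expected empirical eigenvalue distribution of $X$.

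With probability $1-\zeta$ and in time $(m+d)^{1+o(1)}\poly(1/\eps,1/\sigma)\log(2/\zeta)$, one can compute a probability measure on $\mathbb C$ within Wasserstein-1 distance $\eps$ of $\nu$.
\end{corollary}

The off-diagonal noise preserves zeros and respects diagonal similarity. Dense additive noise does neither.

\section{Proof of Theorem \ref{thm:opt}}\label{sec:opt}

We first show that $f$ is smooth relative to $S$. We then control the errors of one step and bound its cost. Write
\[
D(a',a)=S(a')-S(a)-\langle r(a),a'-a\rangle=\sum_ew_e(a)\,\psi(a'_e-a_e),\qquad
\psi(x)=\tfrac12(\exp(2x)-1-2x).
\]
We use two elementary inequalities, valid for all real $x$:
\begin{equation}\label{eq:psi}
|x|\le\psi(x)+\tfrac12,\qquad \tfrac12\exp(2x)\le2\psi(x)+1 .
\end{equation}

\subsection{Relative Smoothness}

For a matrix $K$, put
\[
\mathcal K=\begin{pmatrix}0&K\\-K^*&0\end{pmatrix},\qquad G=(I+\mathcal K)^{-1}.
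\]
Then $\det(I+\mathcal K)=\det(I+K^*K)$, $\|G\|\le1$, and the diagonal of $G$ is $\mu(K)$.

\begin{lemma}\label{lem:smooth}
If $|X_e|^2\le c_e$ for all $e$, then $\nabla f(a)=-\mu(K(a))$ and $0\preceq\nabla^2f\preceq\nabla^2S$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the matrix $\mathcal K$ for $K=X$. Then $f(a)=\frac12\log\det(\diag(\exp(-2a))+\mathcal X)$. Differentiating gives
\[
\partial_vf=-G_{vv},\qquad \partial_u\partial_vf=2\big(\mathbb 1_{u=v}G_{vv}-G_{uv}G_{vu}\big).
\]
Let $J$ be diagonal, equal to $1$ on rows and $-1$ on columns. We have $G^*=JGJ$ and $G+G^*=2GG^*$. Hence
\[
G_{uv}G_{vu}=J_uJ_v|G_{uv}|^2,\qquad G_{uu}=\sum_v|G_{uv}|^2 .
\]
For $b\in\R^V$ and $H=J\diag(b)$, it follows that
\[
b^\top\nabla^2f\,b=\sum_{u,v}|G_{uv}|^2(J_ub_u-J_vb_v)^2=\|HG-GH\|_F^2 .
\]
This is non-negative. Since $HG-GH=-G(H\mathcal K-\mathcal KH)G$, it is at most
\[
\|H\mathcal K-\mathcal KH\|_F^2=2\sum_e|K_e|^2b_e^2\le2\sum_ew_eb_e^2=b^\top\nabla^2S\,b .
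\]
\end{proof}

Fix a partition of $V$, and let $F$ be the set of edges between clusters. Let $f^\circ$ be the function $f$ for the matrix $X$ with its entries in $F$ set to zero. Lemma~\ref{lem:smooth} also applies to $f^\circ$.

\begin{lemma}\label{lem:mask}
For every $a$, we have $|f(a)-f^\circ(a)|\le\frac12\sum_{e\in F}w_e(a)$.
\end{lemma}

\begin{proof}
Write $\mathcal K=\mathcal K^\circ+\mathcal E$, where $\mathcal E$ contains the entries in $F$. Let $h(s)=\frac12\log\det(I+\mathcal K^\circ+s\mathcal E)$. The matrix $(I+\mathcal K^\circ)^{-1}$ is block diagonal with respect to the clusters, and $\mathcal E$ has zero diagonal blocks. So $h'(0)=0$. All the matrices $(I+\mathcal K^\circ+s\mathcal E)^{-1}$ have norm at most $1$, so
\[
|h''(s)|\le\tfrac12\|\mathcal E\|_F^2\le\sum_{e\in F}w_e(a).
\]
Taylor's theorem gives the claim.
\end{proof}

\subsection{Approximation Error of One Step}

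The minimizer may be very far from the current point. So even a small gradient error can cause a large loss, if it pushes across a cut of small weight. The partition prevents this.

Fix an iteration. Write $a=a^t$ and $\mu^\circ=\mu(K^\circ)$. Let $\xi=\hat\mu-\mu^\circ$ be the error after the balancing step, and put $R=3/\gamma$.

\begin{lemma}\label{lem:step}
Suppose that $r(a)\le R$ in every coordinate, and that the estimate of $\mu^\circ$ has the stated accuracy. Then:
\begin{enumerate}
\item[(a)] $|\langle\xi,a'-a\rangle|\le\chi\big(D(a',a)+Rd/2\big)$ for every $a'$.
\item[(b)] The target $y=(4r(a)+\hat\mu)/(4+\gamma)$ satisfies the hypothesis of Lemma~\ref{lem:scale}, and $y\le R-1/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any rectangular matrix $K$, the difference $\tr(I+KK^*)^{-1}-\tr(I+K^*K)^{-1}$ equals the number of rows minus the number of columns. So $\mu^\circ-\one$ is balanced on every cluster. The balancing step therefore moves each coordinate by at most $\chi\phi/2$. Afterwards $\xi$ is balanced on every cluster and $\|\xi\|_\infty\le\chi\phi$.

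Regard $\xi$ as a supply on the rows and a demand on the columns. A subset $A$ of a cluster $P$ has net supply at most $\chi\phi\min(|A|,|P\setminus A|)$ in absolute value. By Lemma~\ref{lem:exp}, this is at most $\chi$ times the weight of the cut. The max-flow min-cut theorem gives
\begin{equation}\label{eq:route}
\xi=Bp\quad\text{for some $p$ with }|p_e|\le\chi w_e(a).
\end{equation}
Thus $|\langle\xi,a'-a\rangle|\le\chi\sum_ew_e(a)|a'_e-a_e|$. Part (a) follows from \eqref{eq:psi} and $\sum_ew_e(a)\le Rd$.

For (b), write
\[
4r(a)+\hat\mu=\big[r(a)+\mu^\circ-\one\big]+\big[3r(a)+\xi\big]+\one .
\]
The second bracket is the marginal vector of a non-negative vector, by \eqref{eq:route}.

The first bracket is the gradient at $a$ of $q(x)=S(x)-f^\circ(x)-\sum_vx_v$. This function is convex by Lemma~\ref{lem:smooth}, and $q\le S$. If $b_e\le0$ for all $e$, then $q$ is bounded above on the ray $\{a+sb:s\ge0\}$, so $\langle\nabla q(a),b\rangle\le0$. By Farkas' lemma, the first bracket is also the marginal vector of a non-negative vector.

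Together with \eqref{eq:one}, this gives the hypothesis of Lemma~\ref{lem:scale}. Finally $\hat\mu\le2$, so $y\le(4R+2)/(4+\gamma)\le R-1/5$.
\end{proof}

By induction, $r(a^t)\le R$ for all $t$. Hence all rows and columns of $K(a^t)$ and $K^\circ$ have squared norm at most $R$.

\subsection{Cost of the Stochastic Estimates}

The operator norm of $K$ may still be large, so we use coordinate descent in place of a polynomial expansion.

\begin{lemma}\label{lem:est}
Let $K$ have at most $m$ non-zero entries, where $m\ge d$, and let its rows and columns have squared norm at most $R$. Suppose $1\le R,\,1/\theta\le m^{O(1)}$. With high probability, and in expected time $m\,\poly(R,1/\theta,\log m)$, one can estimate every coordinate of $\mu(K)$ within $\theta$, and $\log\det(I+K^*K)$ within $\theta d$.
\end{lemma}

\begin{proof}
The matrix $A=I+K^*K$ satisfies $A\succeq I$ and $A_{vv}\le1+R$. To solve $Ax=z$, repeatedly minimize the $A$-norm of the error along a uniformly random coordinate \cite{ll}. Each step multiplies the expected squared error by at most $1-1/(d(1+R))$. If we maintain $Kx$, a step has expected cost $O(m/d)$. So accuracy $m^{-C}$ takes expected time $O(mR\log m)$.

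For a Rademacher vector $z$, the variable $z_v\,\mathrm{Re}(A^{-1}z)_v-(A^{-1})_{vv}$ is a Rademacher sum whose coefficient vector has norm at most $1$. By Hoeffding's inequality, $O(\theta^{-2}\log m)$ vectors estimate the whole diagonal within $\theta$. This is the estimator of \cite{bks}. The matrix $I+KK^*$ is treated in the same way.

Finally,
\[
\log\det A=\int_0^1q(s)\,ds,\qquad q(s)=\frac{d-\tr(I+sK^*K)^{-1}}{s}.
\]
The function $q$ is non-negative and decreasing, and $q(0^+)=\|K\|_F^2\le Rd$. So the Riemann sum at the points $k/N$, for $1\le k\le N=\lceil2R/\theta\rceil$, has error at most $\theta d/2$. Estimating the diagonal of each $(I+sK^*K)^{-1}$ within $\theta/(2N)$ adds an error of at most $\theta d/2$.
\end{proof}

\subsection{Convergence}

We first locate a minimizer. By \eqref{eq:one}, $\sum_va_v=\sum_e\bar p_ea_e$. So $\Phi$ depends only on the numbers $a_e$, and
\[
\Phi(a)\ge\sum_e\Big(\frac\gamma2c_e\exp(2a_e)-\bar p_ea_e\Big).
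\]
Each summand is at least $-m^{O(1)}$ and tends to infinity as $|a_e|\to\infty$. Hence a minimizer $a^\star$ exists. Since $\Phi(a^\star)\le\Phi(a^0)\le m^{O(1)}$, we have $|a_e^\star|\le m^{O(1)}$ for every $e$. Normalizing one vertex in each connected component gives $\|a^\star\|_\infty\le m^{O(1)}$.

Stationarity gives $\gamma r(a^\star)=\mu(K(a^\star))\le\one$, and therefore
\begin{equation}\label{eq:star}
\sum_ew_e(a^\star)\le d/\gamma .
\end{equation}

Take the constant $C$ in Lemma~\ref{lem:scale} large. Then each term caused by the inexactness of ${\tt Scale}$ below is at most $\rho:=\eps d/100$, because all iterates and $a^\star$ are bounded by a fixed power of $m$.

Put $D_t=D(a^\star,a^t)$. Since $\log\det(I+K^*K)\le\|K\|_F^2$,
\[
-\sum_va_v^\star\le\Phi(a^\star)\le\Phi(a^0)\le2S(a^0)-\sum_va_v^0 .
\]
Also $r(a^0)$ equals $\one$ up to the scaling error, so $2S(a^0)\le d+\rho$. With \eqref{eq:star},
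\begin{equation}\label{eq:D0}
D_0\le S(a^\star)+\sum_v(a^0_v-a_v^\star)+\rho\le\frac d{2\gamma}+d+2\rho\le\frac{2d}\gamma .
\end{equation}

Now consider iteration $t$. Write $a=a^t$, $a^+=a^{t+1}$ and $\Delta=\sum_{e\in F}w_e(a)\le\eta d$. Lemma~\ref{lem:mask} and \eqref{eq:psi} give
\[
f(a^+)\le f^\circ(a^+)+2D(a^+,a)+\Delta .
\]
Lemma~\ref{lem:smooth} gives
\[
f^\circ(a^+)\le f^\circ(a)-\langle\mu^\circ,a^+-a\rangle+D(a^+,a).
\]
Define
\[
h(x)=-\langle\hat\mu,x-a\rangle+\gamma S(x)+4D(x,a).
\]
The last two inequalities and Lemma~\ref{lem:step}(a) yield
\begin{equation}\label{eq:a}
\Phi(a^+)\le f^\circ(a)+h(a^+)+\Delta+\chi Rd/2 .
\end{equation}
The function $h$ is $(4+\gamma)S$ plus an affine function. Its gradient at $a^+$ is $(4+\gamma)(r(a^+)-y)$, where $y$ is the target passed to ${\tt Scale}$. Hence
\begin{equation}\label{eq:b}
h(a^+)\le h(a^\star)-(4+\gamma)D_{t+1}+\rho .
\end{equation}
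By Lemma~\ref{lem:step}(a) again,
\begin{equation}\label{eq:c}
h(a^\star)\le-\langle\mu^\circ,a^\star-a\rangle+\gamma S(a^\star)+(4+\chi)D_t+\chi Rd/2 .
\end{equation}

It remains to compare the tangent plane of $f^\circ$ with $f(a^\star)$. The deleted entries may be large at $a^\star$, so we pass through the midpoint $\bar a=(a+a^\star)/2$. There $w_e(\bar a)=\sqrt{w_e(a)w_e(a^\star)}$. By Cauchy--Schwarz and \eqref{eq:star}, $\sum_{e\in F}w_e(\bar a)\le\sqrt{\Delta d/\gamma}$. Using the convexity of $f^\circ$, then Lemma~\ref{lem:mask}, then the convexity of $f$, we get
\begin{align}
f^\circ(a)-\langle\mu^\circ,a^\star-a\rangle&\le2f^\circ(\bar a)-f^\circ(a)\notag\\
&\le2f(\bar a)-f(a)+\sqrt{\Delta d/\gamma}+\Delta/2\notag\\
&\le f(a^\star)+\sqrt{\Delta d/\gamma}+\Delta/2 .\label{eq:d}
\end{align}

Combine \eqref{eq:a}--\eqref{eq:d} and use $\chi\le\gamma$:
\[
\Phi(a^{t+1})\le\Phi^\star+(4+\gamma)(D_t-D_{t+1})+\chi Rd+\tfrac32\eta d+d\sqrt{\eta/\gamma}+\rho .
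\]
The last four terms sum to at most $\eps d/4$. Averaging over $t$ and using \eqref{eq:D0},
\[
\Phi^\star\le\min_{1\le t\le T}\Phi(a^t)\le\Phi^\star+\frac{10d}{\gamma T}+\frac{\eps d}4\le\Phi^\star+\frac{\eps d}2 .
\]
Each $\Gamma_t$ has error at most $\eps d/2$, so $|\Gamma-\Phi^\star|\le\eps d$.

There are $O(1/(\eps\gamma))$ iterations, and $\chi\phi=\eps^3\gamma^2/m^{o(1)}$. Lemmas~\ref{lem:scale}, \ref{lem:exp} and~\ref{lem:est} bound the expected cost of each iteration by $m^{1+o(1)}\poly(1/\eps,1/\gamma)$. A union bound over the subroutine calls and Markov's inequality for the total time complete the proof.

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

The lower bound is \eqref{eq:upper}. For the upper bound we compare both $\Phi^\star$ and $\log|\det X|$ with
\[
Q_\lambda=\E_{g'}\big|\det\big(X+\sqrt\lambda\,(s_eg'_e)_{e\in E}\big)\big|^2 ,
\]
where $X$ is held fixed and $g'$ is a fresh Gaussian array.

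Let $X_{-I,-J}$ denote $X$ without the rows in $I$ and the columns in $J$. Expand the determinant in $g'$. The monomials correspond to matchings and are orthonormal. Hence
\begin{equation}\label{eq:Q}
Q_\lambda=\sum_{|I|=|J|}\lambda^{|J|}\,|\det X_{-I,-J}|^2\ \mathrm{per}\big((s_{uv}^2)_{u\in I,v\in J}\big).
\end{equation}

\subsection{A Capacity Bound}

Write $z^J=\prod_{v\in J}z_v$, and let $[z^Jy^J]F$ denote the coefficient of $z^Jy^J$ in $F$.

\begin{lemma}\label{lem:cap}
Let $F(z_1,\dots,z_d,y_1,\dots,y_d)$ have non-negative coefficients and degree at most one in each $y_v$. Suppose that $F(z,-y)$ is stable or zero. Then for every $\delta>0$,
\[
\inf_{z>0}F(z,1/z)\le\exp(\delta d)\sum_{J\subseteq[d]}\delta^{-|J|}\,[z^Jy^J]F .
\]
\end{lemma}

\begin{proof}
Put $F'=(1+\delta^{-1}\partial_{z_d}\partial_{y_d})F|_{z_d=y_d=0}$. By the closure properties of stable polynomials, $F'$ satisfies the same hypotheses in $d-1$ pairs of variables. By induction it suffices to fix positive values of the other variables and show that $\inf_{z_d>0}F|_{y_d=1/z_d}\le\exp(\delta)F'$.

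With those values fixed, write $F=A(z)+yB(z)$, where $z,y$ now stand for $z_d,y_d$. We must show
\begin{equation}\label{eq:two}
\inf_{z>0}\big(A(z)+B(z)/z\big)\le\exp(\delta)\big(A(0)+B'(0)/\delta\big).
\end{equation}
This is clear if $B=0$. Otherwise we may assume $A(0),B(0)>0$. Indeed, replacing $(z,y)$ by $(z+t,y+t)$ preserves the hypotheses and does not decrease the left side, and the right side is continuous as $t\downarrow0$.

The polynomials $A$ and $B$ have only real roots and non-negative coefficients. So for $z>0$,
\[
A(z)\le A(0)\exp(\alpha z),\qquad B(z)\le B(0)\exp(\beta z),
\]
where $\alpha=A'(0)/A(0)$ and $\beta=B'(0)/B(0)$.

Since $A(z)-yB(z)$ is stable, $\mathrm{Im}\,(A(z)/B(z))\le0$ when $\mathrm{Im}\,z>0$. Thus $(A/B)'(0)\le0$, which says $\alpha\le\beta$. If $\beta=0$, then $A$ and $B$ are constant and we let $z\to\infty$. Otherwise $z=\delta/\beta$ gives \eqref{eq:two}.
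\end{proof}

\begin{lemma}\label{lem:PhiQ}
For every fixed $X$ and every $\delta>0$, we have $2\Phi^\star\le\log Q_{\gamma/\delta^2}+2\delta d$.
\end{lemma}

\begin{proof}
Put $x_u=\exp(-2a_u)$ on the rows and $y_v=\exp(-2a_v)$ on the columns. Then
\[
2\Phi=\log P(x,y)+\gamma\sum_{uv\in E}\frac{s_{uv}^2}{x_uy_v},
\]
where
\[
P(x,y)=\det\begin{pmatrix}\diag(x)&X\\-X^*&\diag(y)\end{pmatrix}=\sum_{|I|=|J|}x^Iy^J\,|\det X_{-I,-J}|^2 .
\]
The polynomial $P(x,-y)$ is stable. Up to sign it is $\det(\diag(x,y)+H)$ with $H$ Hermitian.

Define $\ell_u(z)=(\gamma/\delta)\sum_vs_{uv}^2z_v$. This linear form is non-zero and has non-negative coefficients. So $F(z,y)=P(\ell(z),y)$ satisfies the hypotheses of Lemma~\ref{lem:cap}.

The choice $y=1/z$ and $x=\ell(z)$ makes the penalty term in $2\Phi$ equal to $\delta d$. Therefore
\[
2\Phi^\star\le\delta d+\log\inf_{z>0}F(z,1/z).
\]
Apply Lemma~\ref{lem:cap}. The coefficient of $z^J$ in $\prod_{u\in I}\ell_u(z)$ is $(\gamma/\delta)^{|J|}$ times the permanent in \eqref{eq:Q}. So the sum in that lemma equals $Q_{\gamma/\delta^2}$.
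\end{proof}

\subsection{Effect of Additional Noise}

\begin{lemma}\label{lem:noise}
For every Gaussian matrix as in Theorem~\ref{thm:gap}, $\E\log\big(Q_\lambda/|\det X|^2\big)\le d\sqrt{2\pi\lambda}$.
\end{lemma}

\begin{proof}
The pattern contains a perfect matching, so $\det X\ne0$ almost surely. Define $N_i$ like $Q_\lambda$, but with the fresh noise added only to the first $i$ rows. Then $N_0=|\det X|^2$ and $N_d=Q_\lambda$. It suffices to prove $\E\log(N_i/N_{i-1})\le\sqrt{2\pi\lambda}$.

Condition on all rows of $X$ except row $i$. The cofactors of row $i$ are functions of the fresh noise in the earlier rows. We view them as vectors in the corresponding $L^2$ space, regarded as a real Hilbert space. Expanding along row $i$ gives
\[
N_{i-1}=Y:=\Big\|b_0+\sum_jg_{ij}b_j\Big\|^2,\qquad N_i=Y+\lambda\tau,\qquad \tau=\sum_j\|b_j\|^2 .
\]
Here $b_j$ is $s_{ij}$ times the $j$-th cofactor. None of the vectors $b_0,b_j$ depends on the $g_{ij}$.

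Rotate the Gaussians so that the $b_j$ become orthogonal, with squared norms $\tau_j$ summing to $\tau$. Then $Y$ is a non-negative constant plus a sum of independent terms $(\beta_j+\sqrt{\tau_j}g_j)^2$. For $t>0$,
\[
\E\exp(-tY)\le\prod_j(1+2t\tau_j)^{-1/2}\le(1+2t\tau)^{-1/2}=\E\exp(-t\tau g^2),
\]
where $g$ is a standard Gaussian. Now use the identity
\[
\log(1+\lambda\tau/Y)=\int_0^\infty\exp(-tY)\big(1-\exp(-t\lambda\tau)\big)\frac{dt}t .
\]
It gives
\[
\E\log\Big(1+\frac{\lambda\tau}Y\Big)\le\E\log\Big(1+\frac\lambda{g^2}\Big)\le\frac1{\sqrt{2\pi}}\int_\R\log\Big(1+\frac\lambda{x^2}\Big)dx=\sqrt{2\pi\lambda}.
\]
\end{proof}

\subsection{Combining the Bounds}

Lemmas~\ref{lem:PhiQ} and~\ref{lem:noise}, with $\lambda=\gamma/\delta^2$, give
\[
\E\big[\Phi^\star-\log|\det X|\big]\le\delta d+\frac d\delta\sqrt{\frac{\pi\gamma}2}.
\]
With $\delta=\gamma^{1/4}$, the right side is $(1+\sqrt{\pi/2})\gamma^{1/4}d\le3\gamma^{1/4}d$. This proves Theorem~\ref{thm:gap}.

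\section{Conclusion}

After a small relative perturbation, the log-determinant of every square matrix can be approximated within $\eps d$ in almost-linear time. The perturbation does not make the matrix well conditioned. It makes a convex program over diagonal scalings nearly exact, and that program can be solved with few scaling steps. Two questions remain. One is whether Sinkhorn iterations can replace the flow solver and give a practical method. The other is whether, without a perturbation, the polynomial dependence on $\bar\kappa$ in Corollary~\ref{cor:scaled} is necessary.

\appendix

\section{Proof of Lemma \ref{lem:scale}}\label{app:scale}

We use the following result on entropy-regularized transport \cite[Section 10]{ckl}. For polynomially bounded demands $y$ and costs $\log c_e$, one can find a feasible solution of
\[
\min\Big\{\sum_ep_e\big(\log(p_e/c_e)-1\big)\ :\ Bp=y,\ p\ge0\Big\}
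\]
whose value is within any prescribed inverse polynomial of the optimum. This takes time $m^{1+o(1)}$ and succeeds with high probability.

We may first round the data to inverse-polynomial precision, keeping row and column totals equal on each connected component. The rounded problem still has a strictly positive feasible point, because the given one has entries at least $1/(5m)$. Its optimum therefore has the form $p^\star=w(a)$ for some $a$.

The objective is $1/\|y\|_\infty$-strongly convex on the feasible set. So we obtain $p$ with $\|p-p^\star\|_\infty\le\beta$, for any prescribed inverse polynomial $\beta$. Consider the constraints
\[
w_e(a)\le p_e+2\beta\ \text{ for all }e,\qquad w_e(a)\ge p_e-2\beta\ \text{ whenever }p_e\ge3\beta .
\]
Take logarithms and change the sign of the column variables. These become difference constraints, and the exact scaling satisfies them with inverse-polynomial slack. They remain feasible when tightened to multiples of a smaller inverse polynomial.

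One shortest path computation with negative weights \cite{bnw} solves the system in near-linear time. The solution satisfies $|w_e(a)-p_e^\star|\le5\beta$ for all $e$. Its coordinates are lengths of paths with at most $2d$ edges, so $\|a\|_\infty=O(d(\max_e|\log c_e|+\log m))$.

\section{Proof of Corollary \ref{cor:mean}}

Condition on all rows but one. Then $Y=|\det X|^2$ is a non-negative polynomial of degree at most two in Gaussian variables. The Carbery--Wright inequality \cite{cw} gives $\Pr[Y\le t\,\E Y]=O(\sqrt t)$. Markov's inequality gives $\Pr[Y\ge\E Y/t]\le t$. So $\log Y$ has conditional variance $O(1)$, and the Efron--Stein inequality gives $\mathbf{Var}[\log|\det X|]=O(d)$.

Let $X'$ be block diagonal with $k=\lceil C/\eps^2\rceil$ independent copies of $X$, for a large constant $C$. By Chebyshev's inequality, $k^{-1}\log|\det X'|$ is within $\eps d/2$ of $\E\log|\det X|$ with probability at least $7/8$. Apply Theorem~\ref{thm:main} to $X'$ with accuracy $\eps/2$ and failure probability $1/8$, and divide the output by $k$. The result is within $\eps d$ with probability at least $3/4$. Take the median of $O(\log(2/\zeta))$ repetitions.

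\section{Proof of Corollary \ref{cor:scaled}}

Deleting the entries that lie in no perfect matching replaces a block triangular matrix by its block diagonal part. It does the same to the inverse, so $\bar\kappa$ does not increase.

Put $X=C$, $c_e=|C_e|^2$ and $\gamma=(\eps/4\kappa)^2$. If $\gamma<1/m$, use elimination. Otherwise, choose a scaling $K=K(a)$ with $\|K\|_F\|K^{-1}\|_F\le2\kappa d$. Multiply it by a scalar so that $\|K^{-1}\|_F^2=\gamma\|K\|_F^2$. Then
\[
\Phi(a)-\log|\det C|=\tfrac12\log\det\big(I+(K^*K)^{-1}\big)+\tfrac\gamma2\|K\|_F^2\le\sqrt\gamma\,\|K\|_F\|K^{-1}\|_F\le\eps d/2 .
\]
Together with \eqref{eq:upper}, this places $\Phi^\star$ within $\eps d/2$ of $\log|\det C|$. Apply Theorem~\ref{thm:opt} with accuracy $\eps/2$ and take a median.

\section{Proof of Corollary \ref{cor:eig}}

By Schur's inequality, $\int|\lambda|^2d\nu\le\E\|X\|_F^2/d\le3$. Define
\[
U(z)=\frac1d\,\E\log|\det(X-zI)|=\int\log|\lambda-z|\,d\nu(\lambda).
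\]
The matrix $X-zI$ is $\sigma/(1+|z|)$-smooth, and its pattern contains the diagonal. So Corollary~\ref{cor:mean} evaluates $U(z)$ to accuracy $\poly(\eps)$, within the claimed time, whenever $|z|=O(1/\eps)$.

Fix a smooth function $\varphi\ge0$, supported in the disc of radius $2$, whose translates by $\mathbb Z^2$ sum to $1$. Put $h=\eps/8$. For $k\in\mathbb Z^2$ with $|hk|\le13/\eps$, let
\[
\varphi_k(z)=\varphi(z/h-k),\qquad p_k=\int\varphi_k\,d\nu .
\]
Place mass $p_k$ at $hk$ and the remaining mass at $0$. The Wasserstein-1 distance from this measure to $\nu$ is at most
\[
2h+\int_{|\lambda|\ge12/\eps}|\lambda|\,d\nu\le\eps/2 .
\]
It therefore suffices to estimate these $O(\eps^{-4})$ weights to accuracy $\poly(\eps)$, and then to clip and renormalize them.

We have $p_k=\frac1{2\pi}\int U\,\nabla^2\varphi_k$, where $\nabla^2$ now denotes the planar Laplacian. Jensen's inequality and the second moment bound give $\int_{|z|\le14/\eps}U^2\le\poly(1/\eps)$. So $\poly(1/\eps)$ uniformly random points in that disc estimate each integral to the required accuracy with probability $3/4$. Taking medians makes all the estimates correct with probability $1-\zeta$.

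\end{document}
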